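# Almost all domino tilings of a large cube are classified by their twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outside a fraction $e^{-cn^2}$ of the domino tilings of the $n\times n\times n$ cube, any two tilings are joined by flips and trits, and two tilings are joined by flips alone exactly when they have the same twist. No refinement or extra space is used. The same holds for all boxes with even sides and bounded aspect ratio. For these boxes this proves a conjecture of Saldanha.

## 1. Introduction

A *tiling* of a box $B\subset\mathbb Z^3$ is a perfect matching, and its edges are *dimers*. A *flip* switches an alternating 4-cycle. A *trit* replaces three mutually perpendicular dimers in a $2\times2\times2$ cube by the other matching of their vertices. Write $M\approx M'$ if $M$ and $M'$ are joined by flips. The *twist* $\operatorname{Tw}$ of Milet and Saldanha is an integer flip invariant.

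Two questions are central to the subject.

1. Are all tilings of a box connected by flips and trits? See [FKMS, HLT, CSW, KS].
2. Is the twist almost always the only flip invariant? Saldanha [S2, Conjecture 1.1(2)] conjectured that, for independent uniform tilings, $\mathbb P(M\approx M'\mid \operatorname{Tw}M=\operatorname{Tw}M')\to1$ as all three sides tend to infinity.

**Previous results.**

- Question 1 has a positive answer for boxes with two floors [MS1].
- After sufficiently many refinements, flips and trits connect all tilings and the twist classifies them under flips [FKMS].
- Every tiling of a box admits at least one flip or trit [HLT].
- For cylinders over a *fixed* regular base, with height tending to infinity, Saldanha [S2] proved the limit in Question 2 and the existence of a giant flip–trit component. Many bases are regular [S1, M2].
- For many bases with a bottleneck, every flip component is exponentially small (de Marreiros [M1]).

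The probabilistic results use a finite transfer matrix, and the positive ones rely on entirely vertical floors. They do not apply to cubes, for which [M1] reports only experimental evidence.

**New results.** Let $\mathbb P$ be the uniform measure on tilings.

**Theorem 1.** For every $\lambda\ge1$ there is $c>0$ such that the following holds for large $n$. If the sides of $B$ are even and lie in $[n,\lambda n]$, there is a set $\mathcal G$ of tilings with $\mathbb P(\mathcal G)\ge1-e^{-cn^2}$ such that:

- (a) two tilings in $\mathcal G$ are joined by flips if and only if they have the same twist;
- (b) any two tilings in $\mathcal G$ are joined by flips and trits.

**Corollary 2.** For these boxes, with a smaller $c>0$:

- (a) $\mathbb P(M\approx M'\mid \operatorname{Tw}M=\operatorname{Tw}M')\ge1-e^{-cn^2}$.
- (b) Some flip component has probability at least $cn^{-4}$.
- (c) For every integer $|k|\le cn^{8/3}$, one flip component contains all but a fraction $e^{-cn^2}$ of the tilings of twist $k$.

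We also estimate the extra vertical space needed to connect two tilings, as requested in [S1, KS].

**Theorem 3.** There are $C,c>0$ such that, for a cube of large even side $s$:

- (a) any two tilings are joined by flips and trits after adding $Cs$ vertical floors;
- (b) flips alone suffice for this if the twists agree;
- (c) every integer $|k|\le cs^4$ is the twist of a tiling of the cube.

We do not settle Question 1 for *all* tilings, and we do not treat odd sides or unbounded aspect ratios.

**Results used.** Besides classical theorems (Hall, Birkhoff, Ryser, edge isoperimetry in boxes), we use the following.

- **(I1)** [MS2, FKMS] The twist, given by the formula in Section 2, is an integer. Flips preserve it and trits change it by $\pm1$.
- **(I2)** [S1, Theorem 1] Over a rectangle of even area with sides at least 3, two tilings of equal height and twist are joined by flips after adding sufficiently many vertical floors.
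- **(I3)** [CSW] Among random tilings of $\mathbb Z^3$ invariant under even translations, the maximal entropy at a given mean current is concave in the current. It is strictly concave in the interior of the octahedron of currents. By symmetry, measures of maximal entropy therefore have current zero.
- **(I4)** The chessboard estimate [Bi], stated in Section 7.

**Outline.** A random tiling contains a small droplet of vertical dimers, which we grow until it fills the box. The growth is divided into local changes (Section 4). Each change is pushed into the droplet by flips (Section 5), then extracted and absorbed by a central region that stores twist (Sections 2, 3 and 6). Long diagonal staircases of dimers can obstruct the pushing, and Section 7 shows that there are few of them.

Droplet growth is an idea from bootstrap percolation. The words of Section 2 reformulate Saldanha's domino complex. Lemma 6 is a variant of the patching theorem of [CSW].

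**Notation.** Put $\sigma(x)=(-1)^{x_1+x_2+x_3}$. Partition $B$ into $2\times2\times2$ *blocks*. An *even box* is a box made of blocks, and the faces of $B$ are its *walls*.

Let $V$ be the vertical tiling. Two matchings *agree* on a set if its vertices have the same partners in both. *Standard* means agreeing with $V$. If $M$ is standard on an even box and $T$ tiles that box, $M[T]$ is the result of substituting $T$. Unmatched vertices are *monomers*.

We write $Q(x,r)$ and $\Omega(x,r)$ for the $\ell^\infty$ and $\ell^1$ balls in $B$. For a vertex set $Y$, $\partial Y$ is its edge boundary in $B$.

## 2. Twist and words

Orient dimers from even to odd, so that tilings are 1-chains. For horizontal edges $d,d'$ that meet a common column, with heights $z,z'$ and directions $v,v'$, put
$$\langle d,d'\rangle=\tfrac14\operatorname{sgn}(z'-z)\det(v',v,e_3).$$
All other pairs give zero. This is a symmetric bilinear form, and $\operatorname{Tw}M=\frac12\langle M,M\rangle$.

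**Lemma 4.**

- (a) Tilings that agree outside a cube of side $s$ have twists differing by $O(s^4)$.
- (b) $\operatorname{Tw}M[T]=\operatorname{Tw}M+\operatorname{Tw}T$.
- (c) A cube of large even side $s$ has tilings of twist $\ge cs^4$ and $\le-cs^4$ (compare [Mi]).

*Proof.* Let $q$ be a unit square and let $G$ be a tiling or a cycle. If $q$ is vertical, edges not touching $q$ contribute zero to $\langle\partial q,G\rangle$.

If $q$ is horizontal and counterclockwise, each floor above $q$ contributes one quarter of the horizontal flow of $G$ out of the $2\times2$ column through $q$. Floors below contribute with the opposite sign. By conservation of flow, $\langle\partial q,G\rangle$ is one quarter of the upward flow in the eight vertical edges touching $q$.

If $M'-M=\partial S$, then $\operatorname{Tw}M'-\operatorname{Tw}M=\frac12\langle\partial S,M+M'\rangle$. We can take $S$ inside the box where the tilings differ, with area $O(s^4)$. This proves (a) and (b).

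For (c), take two linked rectangular solid tori made of blocks, with thickness of order $s$. Partition them into planar rectangular cycles, horizontal in one torus and vertical in the other. Choose a tiling $M$ in which all these cycles alternate, so that switching them adds coherently oriented sums $\Gamma$ and $\Gamma'$. The alternating sum of the twists of $M$, $M+\Gamma$, $M+\Gamma'$, $M+\Gamma+\Gamma'$ is $\langle\Gamma,\Gamma'\rangle$. Every pair of linked cycles contributes the same value $\pm2$, so one of the four twists has order $s^4$. Reflection reverses its sign. ∎

### Words

Write $B=D\times[1,H]$. A *configuration* places particles on exactly half the sites of $D$. The configuration $\eta_0$ occupies the even sites. A *hop* moves a particle to an adjacent empty site. A *word* is a sequence of successive hops, and a *loop* is a word that returns to its initial configuration. The *depth* of a word is the length of its longest subsequence in which consecutive hops share a site.

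Read the horizontal dimers of a tiling floor by floor, each as a hop from its odd vertex to its even vertex. The vertical stretches in each column have even length, so this gives a loop at $\eta_0$.

Conversely, a *schedule* of such a loop assigns odd floors to hops from even sites and even floors to the other hops, preserving the order of hops that share a site. Filling the gaps vertically gives a tiling.

A hop with two vertical dimers directly beneath it can be lowered two floors by two flips. Repeating this leads to the unique lowest schedule, whose height is the depth. Hence **all schedules of a loop in $B$ are flip equivalent**.

The tilings of a block are flip connected, so any axis can serve as the vertical one. In particular, a tiling of an even box can be translated through standard blocks by flips, in steps of length two.

Consider the following relations on words:

- hops with disjoint sites commute;
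- $ee^{-1}=\emptyset$;
- $(a\to b)(c\to d)=(a\to d)(c\to b)$ for each unit square $abcd$.

The second relation is a flip in the lowest schedule. The third is a flip in a schedule with both hops on one floor. Every flip arises from one of these two relations. Thus loops related through words of depth at most $H$ give tilings that are flip equivalent in $2H+4$ floors.

Conjugation defines the twist of a loop at any configuration. It is additive by Lemma 4(b).

**Lemma 5 (extraction).** Let $\rho\ge20$ be an integer, and let $M,M'$ agree outside $\Omega(a,\rho)$. Suppose that $B$ reaches height $a_3+21\rho$, and that $M$ is standard on all blocks meeting
$$\Gamma=\{x\in B:\ 2\rho\le x_3-a_3\le20\rho,\ \ |x_1-a_1|+|x_2-a_2|\le x_3-a_3+\rho\}.$$
Then $M\approx M'[T]$, where $T$ tiles an even box in $\Gamma$ with sides at most $7\rho$. The same holds in each of the six axis directions.

*Proof.* Choose an even $z\in\{a_3+2\rho,a_3+2\rho+1\}$. Let $F,F'$ be the hops of $M,M'$ on floors at most $z$ that lie in the cone
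$$|x_1-a_1|+|x_2-a_2|\le x_3-a_3+\rho.$$
This cone contains $\Omega(a,\rho)$. A later hop sharing a site with a hop in the cone is also in the cone. Hence the two loops can be written $\alpha F\beta$ and $\alpha F'\beta$, where $\beta$ consists of the hops above $z$.

The words $F,F'$ have depth at most $3\rho+2$. Their columns contain no hop in the floors $(z,a_3+20\rho]$. Insert cancelling pairs to pass from $\alpha F\beta$ to $\alpha F'(F'^{-1}F)\beta$. Every intermediate word has a schedule in $B$: keep $\alpha,\beta$ in place and put the rest just above $z$. Finally schedule $F'$ in its original position, and the loop $F'^{-1}F$ in an even box starting near height $a_3+10\rho$.

For another direction, first turn the dimers of the standard blocks in that direction. ∎

## 3. Proof of Theorem 3

Let $D$ be a square of large even side $s$. Write $w\sim w'$ if the relations join $w$ to $w'$ through words of depth $O(s)$. A loop is *small* if its length and the diameter of its support are bounded by an absolute constant. Only finitely many such bounds occur. Small loops have bounded twist by Lemma 4(a).

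For an edge $e$, let $s_e$ exchange the contents of its ends. It is either a hop or the empty word. For a simple path $P=e_1\cdots e_k$, the word
$$t_P=s_{e_1}\cdots s_{e_k}\cdots s_{e_1}$$
exchanges the contents of the ends of $P$ and restores all other sites.

**Step 1: a small loop of twist zero is $\sim\emptyset$.** Suppose a unit square contains exactly one particle or exactly one hole. The two ways of moving it to the opposite corner differ by a trit, so moving it once around has twist $\pm1$.

Call a $3\times3$ square *mixed* if it contains both a particle and a hole. It can be rearranged to contain such a unit square. So it supports a bounded conjugate of such a loop with twist $+1$. Call these conjugates *units*.

Let $w$ be small, of twist zero, and supported in a square $Q$. Choose a bounded square $Q'\supset Q$ of even side at least 4 and of at least twice the area. Boundedly many words $t_P$ in $D\setminus Q$ make $Q'$ half full. Their product has length $O(s)$ and commutes with $w$.

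By (I2) applied to $Q'$, the loop $w$ is then equivalent within $Q'$ to a power of a unit. The exponent is zero because $\operatorname{Tw}w=0$. There are finitely many cases, so this last equivalence uses bounded depth.

**Step 2: units are central.** We show that any two units $\theta,\theta'$ at one configuration satisfy $\theta\sim\theta'$. There are at least $cs$ mixed squares. Using a third unit, we may therefore assume that their squares are disjoint.

Move the square of $\theta$ towards that of $\theta'$ in unit steps, stopping before they overlap. A bounded word in the union of two consecutive squares makes the new square mixed. Let $v$ be the product of these words. Step 1, applied at each step and once more at the end, gives $\theta\sim v\theta'v^{-1}$. Since $v$ commutes with $\theta'$, the claim follows.

A unit can now be moved past any hop, by first replacing it with a unit disjoint from that hop. Also, every small loop is equivalent to a bounded power of a unit.

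Write $w\equiv w'$ if insertion and deletion of units are also allowed, still within depth $O(s)$. Every small loop is $\equiv\emptyset$. Thus every bounded identity between permutations, written in nearby letters $s_e$, holds modulo $\equiv$.

**Step 3: jumps.** Let $P$ be a geodesic from $x$ to $y$. The braid relation gives $t_P\equiv s_{e_k}t_{e_1\cdots e_{k-1}}s_{e_k}$. So for any subpath $P'$ we have
$$t_P\equiv u\,t_{P'}u^{-1},$$
where $u$ uses only edges of $P\setminus P'$. Geodesics are related by changes of single corners. Hence the class of $t_P$ depends only on $\{x,y\}$. Call it the *jump* $t_{xy}$.

We claim that
$$s_e\,t_{xy}\,s_e\equiv t_{s_e(x)s_e(y)}.\tag{1}$$
If $e$ meets $\{x,y\}$, this follows from the definition with a suitable geodesic. Otherwise, let $P'$ consist of the at most three edges of $P$ touching $e$. Then $s_e$ commutes with $u$ and, modulo $\equiv$, with $t_{P'}$.

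Jumps therefore satisfy the defining relations of transpositions in a symmetric group. If $x$ and $y$ have equal contents, $t_{xy}$ cancels, because its middle letter is empty. Such transpositions generate the stabilizer of a configuration. Hence **a loop consisting of boundedly many jumps is $\equiv\emptyset$**.

**Step 4: every loop $w$ at $\eta_0$ of depth $O(s)$ is $\equiv\emptyset$.** We use row–column routing, as in mesh networks.

A word that moves particles only within rows can be reduced, without increasing its depth, until no edge is crossed in both directions. Indeed, between a closest pair of opposite crossings no hop touches that edge, so the pair cancels. A reduced loop is empty.

A reduced word has depth at most $3s$. To see this, note that leftward and rightward hops share no site. Give the label $i+2k$ to the rightward hop from site $i$ of the $k$-th particle from the right. Labels increase along hops sharing a site. Leftward hops are symmetric. The same statements hold for columns.

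We show inductively that each prefix of $w$ is $\equiv\beta\alpha$, with $\beta$ a reduced column word and $\alpha$ a reduced row word. By (1), the next hop can be moved left through $\alpha$. This gives $\beta t\alpha'$, with $t$ a jump and $\alpha'$ a row word.

If $t$ is within a column, absorb it into $\beta$. Otherwise it moves a particle from a column $A$ to a column $A'$, which now has more particles than $A$. Some row therefore allows a jump $r$ from $A'$ back to $A$. The product $tr$ has the same effect as a product $u$ of at most two column jumps. By Step 3,
$$\beta t\alpha'\equiv(\beta u)(r^{-1}\alpha'),$$
and we reduce both factors.

At the end, $w\equiv\beta\alpha$, and the middle configuration has the same row and column sums as $\eta_0$. By Ryser's theorem, it is joined to $\eta_0$ by interchanges on $2\times2$ submatrices. An interchange is both a product of two row jumps and a product of two column jumps. The same replacement therefore turns the middle configuration into $\eta_0$. Both factors are then loops and reduce to the empty word.

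This proves (a). Along the reduction the twist changes in steps of at most one. By Lemma 4(c), there is a constant $K$ such that each integer $|k|\le cs^4$ is the twist of a loop of depth at most $Ks$. Using a square of side about $s/K$ proves (c).

**Step 5: storing the units.** Let $W(s)$ be the least depth that suffices to reduce, by the three relations, every loop at $\eta_0$ of twist zero and depth at most $3Ks$. It is finite by (I2).

On a subsquare of side $s'=2\lceil s/4\rceil$, choose loops $c_k$ of twist $k$ and depth at most $Ks'$, for $|k|\le m=\lfloor cs'^4\rfloor$, with $c_0=\emptyset$. For $k=\pm(qm+r)$ with $q\ge0$ and $0\le r<m$, put $C_k=c_{\pm m}^{\,q}c_{\pm r}$. If $k=O(s^4)$, then $C_k$ has depth $O(s)$. For a unit $\theta$ in the subsquare, $C_k\theta$ is joined to $C_{k+1}$ within depth $O(s)+W(s')$.

Let $w_0,w_1,\dots,\emptyset$ be the reduction from Step 4 of a loop of twist zero. All its twists are $O(s^4)$. Follow the words $C_{-\operatorname{Tw}w_i}\,w_i$. Whenever a unit is to be deleted, move it to the junction by Step 2 and absorb it into the first factor. Insertions are the reverse.

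Thus $W(s)\le O(s)+W(s')$, and so $W(s)=O(s)$. For two tilings of equal twist with loops $w,w'$, apply this to $w^{-1}w'$. This proves (b). ∎

## 4. Gluing

Sections 4 and 5 concern sequences of instances with $R\to\infty$. The sides of $B$ are at least $R$, and everything takes place in a region $Q=Q(b,CR)$. A conclusion valid with relative error $\kappa$ for every fixed $\kappa>0$ holds with relative error $o(1)$, by a diagonal argument.

For a matching $N$, define
$$\operatorname{disc}(N,Q)=\max_{i,\ \text{boxes }P\subset Q}\Big|\sum_{x\in P}\sigma(x)\,1[\{x,x+e_i\}\in N]\Big|.$$
Call $N$ *flat* if this is $o(R^3)$.

Define a fractional perfect matching $p\ge1/6$ of $B$ as follows. Edges lying in zero, one or two walls have weights $4/24$, $5/24$ or $7/24$. Then add $+1/8,-1/8,\dots,+1/8$ along each of the four vertical edges of the box. Put
$$g(x,y)=\sigma(x)\big(1[xy\in N]-p(xy)\big).$$
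This antisymmetric flow has divergence $-\sigma(x)$ at a monomer $x$, and zero elsewhere.

For flat $N$ and $Y\subset Q$,
$$|\partial Y|=O(R^2)\quad\Longrightarrow\quad\sum_{x\in Y}g(x,x+e_i)=o(R^3).\tag{2}$$
Indeed, cut $Q$ into boxes of side about $\kappa R$. By isoperimetry, $Y$ differs from a union of these boxes in $O(\kappa R^3)$ points.

For a flat tiling, the flux of $g$ through a coordinate rectangle is $o(R^2)$. Its $\kappa R$ nearest translates have the same flux up to $O(\kappa R^2)$, and their total flux is $o(R^3)$ by (2). The same argument applies to a piece of an $\ell^1$ sphere that projects bijectively onto a coordinate square.

**Lemma 6 (gluing).** Fix $\kappa>0$ and put $r=\lfloor\kappa R\rfloor$. Let $K_t=\{x\in B:d(x)\le t\}$, and let $N$ be a matching. Assume one of the following.

- (i) The function $d$ is the $\ell^\infty$ distance to a connected union of boundedly many boxes, and $N$ is flat.
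- (ii) The function $d$ is the $\ell^1$ distance to $\Omega(a,j)$. Up to $O(R^2)$ exceptions, $N$ matches the same vertices of $K_r\setminus K_0$ towards $a$ as some flat tiling does.

Suppose that the monomers in $K_r$ lie in $K_0$, and that half of them are even. Then the set $W$ of vertices of $K_r$ not matched out of $K_r$ has a perfect matching.

*Proof.* Suppose not. Hall's theorem gives a partition $W=X\sqcup X'$ with $\sum_X\sigma>0$, in which every edge from $X$ to $X'$ starts at an odd vertex. Exchanging colours exchanges the roles of $X$ and $X'$. We have $|\partial W|=O(R^2)$ and
$$0<\sum_X\sigma=\sum_{x\in X,\,y\notin X}\sigma(x)p(xy).$$
Edges to $X'$ contribute at most $-1/6$ each, so $|\partial X|=O(R^2)$.

For $0\le t\le r-2$, let $X_t=X\cap K_t$. Let $a_t$ count the edges from $X_t$ to $X'$, and let $G_t$ be the flux from $X_t$ to $X\setminus X_t$. The sum of $\sigma$ over the monomers of $X$ equals $\sum_X\sigma$ plus the number of dimers from $X$ to $X'$. Hence $X_0\ne\emptyset$, and the divergence identity on $X_t$ gives
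$$a_t/6\le-G_t\le6|X_{t+1}\setminus X_t|.\tag{3}$$

So $|\partial X_t|\le42|X_{t+1}\setminus X_t|$. Isoperimetry gives $|X\cap K_{r/2}|\ge c_\kappa R^3$. The same bound holds for $X'$.

Cover the connected set $K_{r/2}$ by grid boxes of side about $r/100$. If $a_{\lceil3r/4\rceil}=o(R^2)$, isoperimetry in each pair of adjacent boxes would force all of them to be almost contained in the same one of $X,X'$. This contradicts the two volume bounds. Therefore $a_t\ge c'_\kappa R^2$ for $t\ge3r/4$, and (3) gives
$$-\sum_{3r/4\le t\le r-2}G_t\ge c''_\kappa R^3.$$

In case (i), this sum splits into boundedly many sums of the form (2), over intersections of $X$ with polyhedra, up to an error $O(R^2)$. It is therefore $o(R^3)$, a contradiction.

In case (ii), up to $O(R^2)$ the sum is the total flux entering the relevant vertices of $X$ from their inward neighbours. This depends only on which of these vertices are matched inward. We may replace $N$ by the flat tiling and obtain the same contradiction. ∎

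To *paste* a flat tiling $N'$ into a flat tiling $N$ on a polyhedron $P$, keep the dimers of $N'$ inside $P$, those of $N$ outside $P$, and all common dimers. The monomers lie along the part of the surface of $P$ where the tilings may disagree, called the *seam*.

If each component of the seam carries equally many even and odd monomers, Lemma 6(i) removes them by changes within distance $o(R)$ of the seam. This condition is automatic for a connected seam. The resulting tiling is flat by (2).

Fix a norm $\|x\|=\sum w_i|x_i|$ with $1\le w_i\le2$, and put $\mathcal B_s=\{x\in B:\|x\|\le s\}$. Assume that the origin is at distance at least $3R$ from the walls.

**Lemma 7 (sweeping).** Let flat tilings $N,N'$ agree on $\mathcal B_R$ and outside $\mathcal B_S$, where $R\le S=O(R)$. There is a sequence of tilings from $N$ to $N'$, all of twist $\operatorname{Tw}N+o(R^4)$, with the following property. For each consecutive pair there is $y\in B$ such that:

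- $|y|_\infty\ge R/10$ and $\|y\|\le S+o(R)$;
- the two tilings differ only within distance $o(R)$ of $y$;
- both agree with $N'$ on $\mathcal B_{\|y\|-o(R)}$, and with $N$ outside $\mathcal B_{\|y\|+o(R)}$.

*Proof.* Let $r=\kappa R$ with $\kappa$ small. Cut $B$ by a grid into even boxes with sides in $[r,2r]$, called *cells*. Let $\mathcal Q$ consist of the cells that meet $\mathcal B_{S+100r}$ and miss $Q(0,R/10)$. A grid edge or face is *inner* if it is surrounded by cells of $\mathcal Q$.

We change $N$ in six rounds, omitting any pasting on a set where the tilings already agree. Distances are in $\ell^\infty$.

1. Paste $N'$ on the cube of radius $r/4$ around each grid vertex.

2. Paste $N'$ on the tube of radius $r/100$ around each grid edge, stopping $r/10$ from its ends. The seam is the connected lateral surface. The tiling now agrees with $N'$ within $r/200$ of all grid edges, and on a neighbourhood of every cell outside $\mathcal Q$.

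3. Around the middle of each inner edge, paste $V$ on a rectangular solid torus of length $r/10$ and radii $r/50$ and $r/10$.

4. The current tiling minus $N'$ has an integer flux $o(R^2)$ through each face. These fluxes form a 1-cycle in the cubical complex whose vertices are the cells of $\mathcal Q$. This complex has $H_1=0$: the complex of all cells meeting $\mathcal B_{S+100r}$ contracts along the axes, and we have removed an open 3-ball. So the cycle is an integer combination of the 4-cycles around inner edges. The complex is bounded, so the coefficients can be chosen to be $o(R^2)$.

   Each solid torus contains at least $cr^2$ disjoint standard rings of blocks. Such a ring consists of four even cycles and can be retiled with circulation $+1$ or $-1$. Retile $o(R^2)$ rings to cancel all the fluxes. The tiling remains flat.

5. For each inner face, paste $N'$ on the slab of half-thickness $r/1000$ around it, stopping $r/400$ from the edges of the face. The seam consists of the two large sides. On each side the monomer imbalance equals, up to sign, the flux of the difference through the face, which is zero.

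6. The tilings now agree next to every interior face. Replace the contents of each cell by $N'$.

There are $O(\kappa^{-3})$ changes, each of diameter $O(r)$. By Lemma 4(a), in any valid order they alter the twist by at most $O(\kappa R^4)$.

Changes in one round have disjoint supports. Give a change in round $i$, whose support contains $y$, the time $\|y\|+Cir$. For large $C$, sorting by time preserves the order of overlapping changes, so the sorted sequence is valid. It has the stated properties with errors $O(r)$. Let $\kappa\to0$ slowly. ∎

## 5. Pushing a change inward by flips

In this section the origin is a point of $B$, and $S_j=\{x\in\mathbb Z^3:|x|_1=j\}$ with $j$ large. The inward neighbours of a point of $B$ lie in $B$, so walls cause no difficulty.

A *placement* of $U\subset S_j$ is an injection $m:U\to S_{j-1}$ sending each point to a neighbour. Points of $S_{j-1}$ outside its image are *free*. A *slide* changes one value $m(u)$ to a free neighbour of $u$.

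If $|u|_\infty>0.8j$, let $\pi(u)$ be the inward neighbour of $u$ along its largest coordinate. A slide is *safe* if $|u|_\infty\le0.85j$, or if its old or new value is $\pi(u)$.

Fix $0<\delta\le10^{-3}$ and a small absolute constant $c_1$. Put $q=\lceil j/1000\rceil$. A *window* is a subset of $S_j$ in an open coordinate half-space whose other two coordinates fill a square of side $\lceil c_1\delta j\rceil$. Call $U$ *porous* if:

- (P1) any $q$ consecutive points on an edge of the octahedron $S_j$ include at least $\delta j$ points outside $U$;
- (P2) $U$ contains at most three quarters of each window.

An *escape path* from $w\in S_{j-1}$ is a simple path $w=w^0,u^0,w^1,\dots,w^k$ with $m(u^i)=w^i$ and $w^k$ free. Sliding $u^{k-1},\dots,u^0$ frees $w$. Throughout, the image differs from the original image in at most two points.

**Lemma 8.** Let $m$ be a placement of a porous set, and let $w\in S_{j-1}$.

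- (a) If $|w|_\infty\le0.9j$, there is an escape path within $\ell^\infty$ distance $j/100$ of $w$.
- (b) If $w_1>0.8j$ and $w$ is not the image of $w+e_1$, there is an escape path with safe slides on which $x_1\le\max(w_1,0.81j)$. The same holds in the other five directions.

*Proof.* (a) By symmetry, assume $w_1,w_2\ge0.05j-1$. Put $X_0=\{w\}$. While $X_t$ has no free point, let $A_t=m^{-1}(X_t)$, and let $X_{t+1}$ be the set of inward neighbours of $A_t$. These sets increase.

Use $(x_1,x_3)$ as coordinates on both spheres near $w$. Then $X_{t+1}$ is the union of $A_t$, its shift to the left, and its shift towards the row $x_3=0$. Put $s_t=|X_{t+1}|-|X_t|=|X_{t+1}\setminus A_t|$. It follows that $A_t$ has:

- at most $s_t$ maximal horizontal intervals;
- at most $2s_t$ maximal vertical intervals that miss the row $x_3=0$.

In particular $s_t\ge1$, so $A_t$ eventually has width or height at least $q$. The columns it meets are consecutive. So are the rows, except that row 0 may be skipped. From then on $s_t\ge\delta j/2$. This follows from the first bound if the height is large, and from the second bound and (P1) if the width is large.

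After $q$ more steps, $|A_t|\ge\delta jq/2$. By (P2) and isoperimetry in each window, the perimeter of $A_t$ is then at least $cq/c_1$. It is also at most $6s_t+2j$. If $c_1$ is small enough, $s_t\ge5000j$ from now on.

After $q$ further steps, $|X_t|\ge5j^2>|S_{j-1}|$, which is impossible. So a free point is reached earlier. Until then each coordinate has moved by at most $6q+O(1)<j/100$, which also justifies the choice of coordinates.

(b) If $w$ is not free, then $u=m^{-1}(w)$ has $u_1=w_1$. Continue to $u-e_1$, which is not the image of $u$. Repeat until a free point is reached or $x_1=\lfloor0.8j\rfloor$. In the latter case apply (a) and erase loops. All the resulting slides are safe. ∎

**Lemma 9.**

- (a) If $m$ is a placement of $U$ and $U'$ is porous, then $U'$ has a placement $m'$ with $|m(U)\triangle m'(U')|\le|U\triangle U'|$.
- (b) Let $m,m'$ be placements of one porous set, with images differing from a set $Z$ in at most $k$ points. They are joined by safe slides through placements whose images differ from $Z$ in at most $k+4$ points.

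*Proof.* (a) Delete $U\setminus U'$ and add the new points one at a time. Lemma 8 frees a neighbour of each new point $u$, namely $\pi(u)$ if $|u|_\infty>0.9j$. Each addition adds exactly one point to the image.

(b) First allow all slides. The difference of the two matchings consists of cycles and of paths with both ends in $S_{j-1}$. Each path can be switched by slides. Switch first the paths that reduce the distance to $Z$. Between switches the distance is then at most $k$.

Each cycle contains a point to which Lemma 8 applies. Otherwise the cycle would lie in one cap, say $x_1>0.9j$, with $m(u)=u-e_1$ throughout. But then $m$ and $m'$ would give different sums of first coordinates on the same image.

Take an escape path from the cycle, starting at its last point $w^0=m(u^0)$ on the cycle. Free $w^0$. Slide the other points of the cycle to their new positions, then slide $u^0$ to $m'(u^0)$, and restore the rest of the escape path. So far the distance to $Z$ never exceeds $k+2$.

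Finally consider an unsafe slide of $u$ from $v$ to $v'$, say with $u_1=v_1=v'_1>0.85j$. Lemma 8(b) frees $\pi(u)$ without touching $u,v,v'$. Slide $u$ from $v$ to $\pi(u)$ to $v'$, and restore the escape path. This adds at most two to the distance. ∎

Fix $j_0$. A *$j$-stack* consists of sets $U_i\subset S_i\cap B$ for $j_0\le i\le j$, and placements $m_i$ of $U_i$ for $i>j_0$, such that
$$U_{i-1}=(S_{i-1}\cap B)\setminus m_i(U_i).$$
A tiling gives a stack, in which $U_i$ is the set of points matched inward. A *move* is a flip among the dimers of the stack, or a slide in its lowest placement. Two stacks are *$k$-close* if their sets $U_i$ differ in at most $k$ points for each $i$.

**Lemma 10.** Fix a reference stack, and put $k^*=k+6(j-j_0)$. Suppose that at every level all sets within $k^*$ points of the reference set are porous. Then two $j$-stacks with the same top set, both $k$-close to the reference, are joined by moves through $k^*$-close stacks.

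*Proof.* We use induction on $j$. Join the top placements by safe slides, using Lemma 9(b). This settles $j=j_0+1$. In general, the resulting sets $U_{j-1}$ are within $k+4$ points of the reference.

Consider one slide of $u$ from $v$ to $v'$, and let $w=v+v'-u\in S_{j-2}$. Before the slide, $v'\in U_{j-1}$ and $v\notin U_{j-1}$. Place $U_{j-1}\setminus\{v'\}$ using Lemma 9(a) and the reference placement.

We can now free $w$. If $|u|_\infty\le0.85j$, use Lemma 8(a). Otherwise, say $u_1>0.85j$. Since the slide is safe, $w+e_1$ is one of $v,v'$. It is not in the domain, so Lemma 8(b) applies.

Send $v'$ to $w$, and extend downward by Lemma 9(a). This gives a $(k+6)$-close $(j-1)$-stack containing the dimer $v'w$. By induction, we can move the current lower stack to this one. The flip
$$\{uv,\ v'w\}\longrightarrow\{uv',\ vw\}$$
then performs the slide, and the lower stack remains $(k+6)$-close. After the last slide, apply the induction hypothesis once more. ∎

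A *diagonal* of length $\ell$ is a set $\{x+t(e-e'):0\le t<\ell\}$, together with the perpendicular signed unit vectors $e,e'$. A point $z$ on it is *open* if $z\notin B$, or if its partner is neither $z+e$ nor $z+e'$. In $V$, at least one of any two consecutive points is open.

**Proposition 11.** Let $0<\delta\le10^{-3}$ and $\delta'=\delta/100$. Let $N$ be a flat tiling, $a\in B$, and $\rho=\Theta(R)$. Suppose that every diagonal of length $\lceil\rho/2000\rceil$ in a coordinate plane through $a$, within $\ell^1$ distance $2\rho$ of $a$, has at least $\delta\rho$ open points.

Let a tiling $N'$ differ from $N$ only within distance $o(R)$ of a point $y$ with $|y-a|_1=\rho$. Then $N$ is joined to $N'$ by flips inside $\Omega(a,(1+\delta')\rho)$ and retilings inside $\Omega(a,(1-\delta')\rho)$.

*Proof.* Take $a=0$, and put
$$J=\lfloor(1+\delta')\rho\rfloor,\qquad j_0=\lfloor(1-\delta')\rho\rfloor-1,\qquad j_1=\lfloor(1-2\delta')\rho\rfloor.$$
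For $j_1\le j\le J$, let $U_j$ be the set matched inward by $N$.

The flux into a window $P$ from its inward neighbours is $\pm(|U_j\cap P|-\frac12|P\cap B|)+O(R)$. By flatness it is $o(R^2)$. The edges of $S_j$ are diagonals, with $e,e'$ pointing inward, and their open points are outside $U_j$. Consequently $U_j$ remains porous, with parameter $\delta/4$, after arbitrary changes within distance $o(R)$ of $y$ and at $13\delta'\rho$ other points.

Switch the cycles of $N\triangle N'$ one at a time, by deleting a dimer and moving one monomer around the cycle. This gives matchings $N_0=N,\dots,N_T=N'$, each with at most two monomers. Consecutive matchings differ in at most two edges.

Starting from the top set $U_J$, Lemma 9(a) turns each $N_t$ into a stack, changing at most two points of each inward set. For $t=0$ and $t=T$, use the stack of the tiling itself. Consecutive stacks are $O(1)$-close. Lemma 10, with one of them as reference, joins them by moves. All sets encountered are porous by the previous paragraph.

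Each stack encountered extends to a tiling that agrees with $N$ outside $\Omega(0,J)$. To see this, extend it down to level $j_1$ by Lemma 9(a), with $O(R)$ differences from $N$ on each level. Leave the remaining inner vertices unmatched, and apply Lemma 6(ii) with $K_0=\Omega(0,j_1)$ and $K_r=\Omega(0,j_0)$.

A flip of the stack leaves $U_{j_0}$ unchanged, so it is a flip of the tiling. A slide in the lowest placement, together with a new filling, is a retiling inside $\Omega(0,j_0+1)$. A final retiling produces $N'$. ∎

## 6. Growing the droplet

Scales $R$ are now large powers of two. Put $\Lambda=240\lambda$, and fix three small constants in the following order.

- Let $\mu$ be a negative power of two. Let $G_R$ be the even cube of side $\mu R$ whose lowest corner block contains the origin. Choose $\mu$ so that every cube of side $3\mu R$ containing $G_R$, with the extra floors of Theorem 3, lies in $Q(0,R/100)$.
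- Choose $\nu>0$ so that every integer $|k|\le4\nu R^4$ is the twist of a tiling of $G_R$.
- Choose $\theta<\mu/1000$ so that retiling a cube of side $25\theta R$ changes the twist by at most $\nu R^4$.

If $N$ is standard on $Q(0,R/100)$, let $N[k]$ denote $N$ with a tiling of twist $k$ substituted in $G_R$. Its flip class is well defined by Theorem 3(b).

Put $\ell=\lfloor\theta R/10^4\rfloor$. A diagonal of length $\ell$ contained in $B$ is *$\delta$-blocked* if it has fewer than $\delta\ell$ open points. Given $b\in B$, call a plane $x_i=t$ *clear* if it contains no $\delta$-blocked diagonal lying in $Q(b,2\Lambda R)$.

The point $b$ is *$(\varepsilon,\delta)$-good for $M$ at scale $R$* if:

- (G1) $\operatorname{disc}(M,Q(b,2\Lambda R))\le\varepsilon R^3$;
- (G2) the three coordinate planes through $b$ are clear, and any $\lfloor\theta R\rfloor$ consecutive parallel planes include a clear one.

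Given $0<\delta\le1/2$, put $\delta'=10^{-8}\delta$ and $\gamma=\delta'/400$. Take $b$ as the origin and use the norm
$$\|x\|=\sum_{i=1}^3(1+i\gamma)|x_i|.$$
Along any diagonal, this function is convex and changes by at least $\gamma$ at each step. Hence a shell of thickness $o(R)$ meets a diagonal in $o(R)$ points.

A *$\tau$-patch of $M$ of radius $s$* is a tiling that is standard on $\mathcal B_s$ and agrees with $M$ outside $\mathcal B_{(1+\tau)s}$.

**Proposition 12.** Given $\delta$, there are $\tau,\varepsilon\in(0,1)$ such that the following holds for large $R$. Suppose the origin is at distance at least $3R$ from the walls, and is $(\varepsilon,\delta)$-good for $M$ at scale $R$.

- (a) $M$ has a $\tau$-patch of radius $R$.
- (b) Let $N,N'$ be $\tau$-patches of radii $R$ and $R'\in[R,\Lambda R]$, and put $\Delta=\operatorname{Tw}N-\operatorname{Tw}N'$. Then $|\Delta|\le\nu R^4$, and $N[k]\approx N'[k+\Delta]$ whenever $|k|\le\nu R^4$.

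*Proof.* For fixed $\tau$ and small enough $\varepsilon$, part (a) follows by pasting $V$ on $\mathcal B_{(1+\tau/2)R}$.

It suffices to prove (b) along any sequence with $\varepsilon,\tau\to0$ and $R\to\infty$. Then $N,N'$ are flat, and Lemma 7 applies. All tilings in its sequence are flat by (2). Consider one step, at a point $y$. The estimates below are uniform over the steps.

*Choice of a centre.* If $|y_i|\le2\theta R$, set $a_i=0$. Otherwise choose a clear plane $x_i=a_i$, with $a_i$ between $0$ and $y_i$ and $\theta R\le|y_i-a_i|\le2\theta R$. Then
$$\rho:=|y-a|_1=|y|_1-|a|_1\in[\theta R,6\theta R].$$

*Open points.* Put $s=\max(R,\|y\|)$. Apart from two shells of thickness $o(R)$, the current tiling is standard on $\mathcal B_s$ and agrees with $M$ outside it. Take a diagonal as in Proposition 11. Its length is at least $5\ell$. There are three cases.

- At least $\ell$ of its points are outside $B$. These are open.
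- At least $\ell$ of its points are in $\mathcal B_s$. Then at least $\ell/2-o(R)$ are open.
- Otherwise it contains $\ell$ consecutive points of $B\setminus\mathcal B_s$. Its plane is clear, so at least $\delta\ell-o(R)$ are open.

In every case at least $10^{-6}\delta\rho$ points are open. Proposition 11 therefore realizes the step by flips in $\Omega(a,(1+\delta')\rho)$ and retilings in $\Omega(a,\rho')$, where $\rho'=\lfloor(1-\delta')\rho\rfloor$. By the choice of $\theta$, all twists encountered are within $2\nu R^4$ of $\operatorname{Tw}N$.

*Replacing a retiling $N_1\to N_2$ by flips.* By symmetry, assume $y_3\le-R/10$. Let $\Gamma$ be the truncated cone of Lemma 5 for $(a,\rho')$. Its points satisfy
$$x_3\le-R/20,\qquad |x|_1\le|a|_1+\rho'\le|y|_1-\delta'\rho,\qquad |x-y|_1\le50\rho.$$
Thus
$$\|x\|\le\|y\|-\delta'\rho+150\gamma\rho\le\|y\|-\delta'\rho/2.$$
The blocks meeting $\Gamma$ also lie above $\Omega(a,(1+\delta')\rho)$, so they are standard. Lemma 5 performs the retiling by flips, leaving an extra tiled box in $\Gamma$.

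Translate this box towards the origin, first vertically and then along the other axes, until it is about to meet $G_R$. It passes only through standard blocks. Merge it with the contents of $G_R$, using Theorem 3(b). By Lemma 4(b),
$$N_1[k']\approx N_2[k'+\operatorname{Tw}N_1-\operatorname{Tw}N_2].$$
Starting from $N[k]$, the stored twist never exceeds $3\nu R^4$ in absolute value, so it always fits in $G_R$. Concatenating all steps proves (b). ∎

Fix $\delta,\tau,\varepsilon$ as above, and a large scale $R_0$. A *good centre* is a point at distance at least $n/4$ from the walls that is good at all scales $R_0\le R\le n/20$. Let $\mathcal G$ be the set of $\tau$-patches of radius $R_0$, over all tilings $M$ and all $(\varepsilon,\delta)$-good centres of $M$.

**Proposition 13.** The set $\mathcal G$ satisfies (a) and (b) of Theorem 1.

*Proof.* Let $N_{R_0}\in\mathcal G$ be a patch of $M$. Choose patches $N_R$ of $M$ at the larger scales. By induction, Proposition 12 gives
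$$N_{R_0}\approx N_R[k_R],\qquad |k_R|\le\nu R^4.\tag{4}$$
At the last scale, $R>n/40$, so $\mathcal B_{\Lambda R}=B$. Thus $V$ is a patch of radius $\Lambda R$, and $N_{R_0}\approx V[k]$, where $k=\operatorname{Tw}N_{R_0}$.

The cube $G_R$ can be translated by flips. By Theorem 3(b), the flip class of $V[k]$ therefore depends only on $k$. By Theorem 3(a), flips and trits join $V[k]$ to $V$. ∎

## 7. Almost every tiling lies in $\mathcal G$

Let $h$ be the entropy per vertex of tilings of $\mathbb Z^3$, and let $Z$ count tilings. Constants may depend on $\lambda$.

**Lemma 14.** $Z(B)\ge\exp(h|B|-Cn^2)$.

*Proof.* We combine an inequality of Heilmann–Lieb type [HL] with the capacity method of Gurvits and of [AO].

Allow nonnegative monomer weights on a bipartite graph $G$, and let $Z$ be the weighted count of matchings. For vertices $u,v$ of opposite colours,
$$Z(G-u)\,Z(G-v)\le Z(G)\,Z(G-u-v).\tag{5}$$
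Indeed, superpose matchings of $G-u$ and $G-v$, and exchange them along the path starting at $u$. By parity this path misses $v$. This is a weight-preserving injection.

To *cut* an edge $uv$, delete it, and add $x$ and $1/x$ to the monomer weights of $u$ and $v$. Let $G$ be the graph after deletion, with the old weights. The partition function was $Z(G)+Z(G-u-v)$, and it increases by $xZ(G-u)+x^{-1}Z(G-v)$. By (5), some $x>0$ increases it by a factor at most 3.

Successively cut all edges between the interior $B^\circ$ and the outer layer of $B$. This gives weights $x_e$ on the inside and $1/x_e$ on the outside, with
$$Z_{\rm in}Z_{\rm out}\le e^{Cn^2}Z(B).$$

A symmetric measure of maximal entropy gives every edge probability $1/6$. Its restriction to $B^\circ$ has entropy at least $h|B^\circ|$. Jensen's inequality gives
$$\log Z_{\rm in}\ge h|B^\circ|+\tfrac16\sum_e\log x_e.$$
The fractional matching $p$ is an average of tilings of $B$, and equals $1/6$ on the cut edges. Hence $\log Z_{\rm out}\ge-\frac16\sum_e\log x_e$. Add the two bounds. ∎

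**Lemma 15.** For each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for large $s$ and $n$ and any $k$ disjoint sets $Q(x,s)$,
$$\mathbb P(\text{each has discrepancy}>\varepsilon s^3)\le\exp(Cn^2-c_\varepsilon ks^3).$$
The constant $C$ does not depend on $\varepsilon$ or $s$.

*Proof.* Call a cube of side $r$ *bad* if, for some $i$, the sum of $\sigma(x)$ over its dimers $\{x,x+e_i\}$ exceeds $\varepsilon r^3/100$ in absolute value.

For some $c>0$ and all large $r$, tilings of $\mathbb Z^3$ induce at most $e^{(h-2c)r^3}$ bad patterns on such a cube. Otherwise, take uniform measures on bad patterns with a fixed direction and sign, and average over even translations. A limit would have entropy $h$ and nonzero current, contradicting (I3).

Take a cubic torus $\mathbb T$ whose side is a multiple of $2r$ in $[2\lambda n,3\lambda n]$. Fixing the dimers across three cutting planes, and repeating the fillings independently in $\mathbb Z^3$, shows that $Z(\mathbb T)\le e^{h|\mathbb T|+Cn^2}$.

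The torus splits into eight boxes with even sides in $[n,3\lambda n]$, one of which is $B$. By Lemma 14, $Z(\mathbb T)\ge e^{h|\mathbb T|-Cn^2}$, and $\mathbb P(E)\le e^{Cn^2}\mathbb P_{\mathbb T}(E)$ for every event $E$ in $B$.

The torus measure is reflection positive across planes between sites. Indeed, given the crossing dimers, the two halves are independent and have mirror-image laws. Badness is reflection invariant. The chessboard estimate (I4) therefore gives, for any $m$ cubes of the $r$-grid,
$$\mathbb P_{\mathbb T}(\text{these cubes are bad})\le\mathbb P_{\mathbb T}(\text{all cubes are bad})^{mr^3/|\mathbb T|}\le e^{-cmr^3}.$$

Fix $r$ large, and let $s\gg r$. A set $Q(x,s)$ of discrepancy above $\varepsilon s^3$ contains at least $\frac\varepsilon2(s/r)^3$ bad grid cubes. There are at most $2^{27(s/r)^3}$ choices for them. A union bound finishes the proof. ∎

At scale $R$, call a family of diagonals in $B$ *separated* if any two in the same coordinate plane are at distance at least $R$.

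**Lemma 16.** For every $\beta>0$ there is $\delta>0$ such that the following holds for large $R$ and $n$. For a separated family of $m$ diagonals of length $\ell$, with $m\ell\ge\beta n^2$,
$$\mathbb P(\text{all are }2\delta\text{-blocked})\le e^{-\delta m\ell}.$$

*Proof.* There is an absolute $\varepsilon_0>0$ with the following property for large $r$. If $\operatorname{disc}(M,Q(x,r))\le\varepsilon_0r^3$, we can retile inside $Q(x,r)$ so that $x$ is open for a prescribed diagonal. To do so, paste $V$ on $Q(x,r/2)$, and then turn the dimers in the block of $x$ perpendicular to the plane of the diagonal. The seam is connected even near walls.

For $R\gg r$, a cube of radius $2r$ contains $O(r^2)$ points of the family. So we can select $k\ge cm\ell/r^2$ points on the diagonals whose sets $Q(x,r)$ are disjoint. By Lemma 15, the probability that half of these sets have discrepancy above $\varepsilon_0r^3$ is at most
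$$2^k\exp(Cn^2-c_{\varepsilon_0}kr^3/2).$$
Choose $r=r(\beta)$ so that this is at most $e^{-m\ell}$.

Condition on all dimers not contained in one of these sets. The fillings of the sets are then independent and uniform. Except with probability $e^{-m\ell}$, at least $k/2$ sets have a filling that makes the selected point open. Each does so with probability at least $\xi=6^{-(2r+1)^3}$. By Chernoff's bound, at least $\xi k/4$ selected points are open, except with probability $e^{-\xi k/16}$. Take $\delta$ small compared with $\xi/r^2$. ∎

### Proof of Theorem 1

**Good centres are abundant.** Let $\beta$ be a small constant, and put $\beta_R=\beta\max(R/n,1/R)$. Summing over the scales gives $\sum_R\beta_R\le4\beta$. Put $m_R=\lceil\beta_Rn^3/R^2\rceil$, so that $m_R\ell\ge c\beta n^2$. Choose $\delta$ by Lemma 16 for the constant $c\beta$. Then choose $\tau,\varepsilon$ by Proposition 12, and finally take $R_0$ large.

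There are at most $(CR^3/\beta)^{m_R}$ families of $m_R$ diagonals. By Lemma 16, except with probability $e^{-cn^2}$, a maximal separated family of $2\delta$-blocked diagonals has fewer than $m_R$ members.

A plane that is not clear for $b$ contains a member of this family within distance $O(R)$ of $b$. So only $O(m_RR^2)$ points lie on a plane that is not clear for them. Likewise, only $O(m_RR^3/(\theta R))$ points have $\lfloor\theta R\rfloor$ planes that are not clear. Thus (G2), with parameter $2\delta$, fails at $O(\beta_Rn^3)$ points.

Suppose (G1), with parameter $\varepsilon/2$, fails at $\beta_Rn^3$ points. Then it fails on $k=\lceil c\beta_Rn^3/R^3\rceil$ disjoint cubes. There are at most $(CR^4/\beta)^k$ choices of these cubes, and $kR^3\ge c\beta n^{5/2}$. By Lemma 15, this has probability at most $e^{-cn^2}$.

Sum over the scales. Except with probability $e^{-cn^2}$, there are at least $n^3/10$ centres that are $(\varepsilon/2,2\delta)$-good.

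**Some centre carries a droplet.** Take a large constant $L$. For a coset $\mathcal L$ of $L\mathbb Z^3$, condition on all dimers not contained in one of the cubes $Q(b,2R_0)$ with $b\in\mathcal L\cap B$. Call the conditioning *favourable* if some compatible tiling $M^*$ has at least $n^3/(10L^3)$ centres in $\mathcal L$ that are $(\varepsilon/2,2\delta)$-good. Except with probability $e^{-cn^2}$, some coset gives a favourable conditioning.

Fix a favourable conditioning and such an $M^*$. At each of these centres $b$, choose a $\tau$-patch of $M^*$ of radius $R_0$. The random tiling $N$ agrees with this patch on $Q(b,2R_0)$ with probability at least $6^{-(4R_0+1)^3}$, independently over $b$. So it agrees at some $b$, except with probability $e^{-cn^3}$.

Restore the contents of $M^*$ in that one cube, and call the resulting tiling $M$. Then $N$ is a patch of $M$, and $M$ differs from $M^*$ only in the other cubes.

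These cubes affect goodness at $b$ only when $R\ge L/(4\Lambda)$. At such scales they occupy a fraction $O(R_0/L)$ of $Q(b,2\Lambda R)$ and of each diagonal of length $\ell$. For large $L$, the point $b$ is therefore an $(\varepsilon,\delta)$-good centre of $M$. Hence $N\in\mathcal G$.

Summing over the $L^3$ cosets gives $\mathbb P(\mathcal G)\ge1-e^{-cn^2}$. Proposition 13 completes the proof. ∎

### Proof of Corollary 2

(a) The twist takes $O(n^4)$ values, so two independent twists agree with probability at least $cn^{-4}$. Apply Theorem 1.

(b) Condition on the dimers crossing the middle horizontal plane. The loop of the tiling is $\alpha\beta^{-1}$, where $\alpha,\beta$ are independent and identically distributed. For a fixed possible value $\alpha_0$, its twist is
$$\operatorname{Tw}(\alpha\alpha_0^{-1})-\operatorname{Tw}(\beta\alpha_0^{-1}).$$
Each term takes $O(n^4)$ values, so $\mathbb P(\operatorname{Tw}=0)\ge cn^{-4}$. Apply Theorem 1.

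(c) Let $R\ge R_0$ be the least scale with $|k|\le\nu R^4$. For a tiling in $\mathcal G$ of twist zero, (4) provides a tiling $N_R[k_R+k]$ of twist $k$ that differs from it only in a cube of side $O(R)$. This map is at most $|B|e^{CR^3}$-to-one. Hence
$$\mathbb P(\operatorname{Tw}=k)\ge cn^{-7}\exp(-C|k|^{3/4}).$$
If $|k|\le c'n^{8/3}$ with $c'$ small, this exceeds $1-\mathbb P(\mathcal G)$ by a factor $e^{c'n^2}$. ∎
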